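\documentclass[12pt]{amsart}
\usepackage{amssymb,geometry,enumitem}
\usepackage[hidelinks]{hyperref}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\SB}{SB}
\DeclareMathOperator{\MU}{MU}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Qq}{\mathbb{Q}}
\newcommand{\Cc}{\mathbb{C}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\Ll}{\mathbb{L}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\rad}{\mathrm{rad}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}
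\begin{abstract}
Let $k$ be a field of characteristic zero whose finite extensions have degree a power of a prime $p$. We show that a complete $k$-variety carrying a coherent sheaf of Euler characteristic prime to $p$ has a point over an extension generated by $p^s$-th roots of elements of $k$, where $p^s$ is comparable to the dimension. This applies to every smooth projective rationally connected variety. Once all $p$-power roots are adjoined, the index of any complete variety equals the g.c.d.\ of the Euler characteristics of its coherent sheaves. The proof uses Morava $K$-theory of large height and an isogeny of a Lubin--Tate formal group. In small dimension we also bound the degree of the extension, and compute the symbol length of a Brauer class from the dimensions of its splitting varieties.
\end{abstract}
\title{Euler characteristics and radical points}
\author{Claude}
\date{Autonomous unpublished manuscript}
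\maketitle

\section{Introduction}
Two integers are attached to a complete variety $X$ over a field: the index $n_X$, which is the g.c.d.\ of the degrees of its closed points, and the g.c.d.\ $d_X$ of the Euler characteristics of its coherent sheaves. The second divides the first, and is often easy to find. For instance $d_X=1$ when $X$ is smooth and geometrically rationally connected, in characteristic zero. Haution \cite[Theorem~5.1]{Hau} bounded the difference between their $p$-adic valuations:
\[
n_p(X)\leq d_p(X)+\Big[\frac{\dim X}{p-1}\Big]
\]
(see also \cite{ELW,Kol}). This is really a statement about \emph{$p$-special} fields, those whose finite extensions have degree a power of $p$. Over such a field it produces a rational point when $d_X=1$ and $\dim X<p-1$. In larger dimension it bounds the degree of some closed point, but says nothing about the nature of its residue field.

We prove that, in every dimension, one can find a point by extracting roots of elements of the base field, with no nested radicals.

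\begin{theorem*}
Let $k$ be a $p$-special field of characteristic zero, and $X$ a complete $k$-variety with $d_X=1$. Let $s\geq1$ be such that $\dim X<(p-1)(p^s+1)$. Then there are $a_1,\dots,a_r\in k^\times$, with $r$ depending only on $p$ and $s$, such that $X$ has a point over
\[
k\big(a_1^{1/p^s},\dots,a_r^{1/p^s}\big).
\]
\end{theorem*}

The exponent $p^s$ cannot be lowered in dimension $p^s-1$ (Example~\ref{ex:fermat}). Let $k^{\rad}$ be the field generated by all $p$-power roots of all elements of $k$. When $k$ contains the $p$-power roots of unity, this is the maximal abelian extension of $k$. Over $k^{\rad}$ the error term in Haution's inequality disappears.

\begin{theorem*}
Let $k$ be a $p$-special field of characteristic zero. Then $n_X=d_X$ for every complete variety $X$ over an algebraic extension of $k^{\rad}$.
\end{theorem*}

Let us compare these statements with earlier work. For Severi--Brauer varieties, the existence of a point over $k^{\rad}$ follows from the Merkurjev--Suslin theorem \cite{MS}, which we do not use. For their Weil restrictions, it amounts to Bogomolov's conjecture on the freeness of the commutator subgroup of a Sylow subgroup of an absolute Galois group \cite{Bog}, in the form involving $k^{\rad}$ due to Positselski \cite{Pos}. The existence of points on all rationally connected varieties is expected over every $C_1$ field, and was established over function fields of complex curves \cite{GHS} and over pseudo-algebraically closed fields of characteristic zero \cite{HX}. We obtain it over $k^{\rad}$, using nothing about the variety besides its Euler characteristic. The closest analogue of the second theorem is the result of Esnault, Levine and Wittenberg \cite{ELW}, who proved that $n_X=d_X$ over $\Cc((t))$.

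The method is as follows. Let $A=(\mu_{p^s})^r$, and let $Z$ be a smooth projective variety. A rational point of the quotient $Z^A/A$ gives a point of $Z$ over a radical extension. To find one, we consider the class of $Z^A$ in the $A$-equivariant Morava $K$-theory of height $h=r+1$, which is a truncated polynomial ring. We show that this class vanishes only to low order at the origin. It can therefore be multiplied by many Euler classes of characters without becoming zero, and each multiplication lowers the dimension of its support. When $h$ is very large, we reach dimension zero.

Several ingredients are classical. Cyclic powers of varieties were used to detect zero-cycles by Rost \cite{Rost}, and underlie the symmetric operations of Vishik \cite{Vis}. The description of power operations through isogenies of formal groups is due to Quillen \cite{Qui} and Ando \cite{And}, and the isogenies themselves to Lubin \cite{Lub}. The main new step is Proposition~\ref{prop:reduce}, which gives a bound on dimensions independent of the height.

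In \S\ref{sect:euler} we translate the condition $d_X=1$ into cobordism. In \S\ref{sect:classes} we introduce equivariant classes, and in \S\ref{sect:reduce} we give a criterion for a quotient to have a rational point. The criterion is verified for $Z^A$ in \S\ref{sect:isogeny}. The two theorems are proved in \S\ref{sect:main}, and illustrated in \S\ref{sect:examples}. Finally \S\ref{sect:small}, which is independent of \S\S\ref{sect:classes}--\ref{sect:main}, treats varieties of small dimension and the question on splitting varieties that closes \cite{Hau}.

\section{Euler characteristic and cobordism}
\label{sect:euler}
Throughout, $p$ is a prime and $k$ is a $p$-special field of characteristic zero. Varieties are integral. Euler characteristics are computed using dimensions over the base field. For a complete variety $X$, the integers $n_X$ and $d_X$ are powers of $p$.

We write $\Omega$ for algebraic cobordism \cite{LM}, and $\Ll=\Omega(k)$ for the Lazard ring, graded by dimension. We use the localisation sequence, homotopy invariance and the projective bundle theorem \cite[Chapter~3]{LM}. We also use generic constancy \cite[\S4.4]{LM}: a class on a smooth variety becomes an $\Ll$-multiple of the fundamental class on some dense open subset. We let $v_1\in\Ll_{p-1}$ be the coefficient of $x^p$ in the $p$-series of the universal formal group law.

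\begin{lemma}
\label{lemm:smooth}
Let $X$ be a complete variety. There is a smooth projective variety $Z$ with a morphism $Z\to X$, such that $\dim Z\leq\dim X$ and the $p$-adic valuation of $\chi(Z,\Oc_Z)$ is $d_p(X)$.
\end{lemma}
\begin{proof}
By d\'evissage, the Grothendieck group of coherent sheaves on $X$ is generated by the push-forwards of the classes $[\Oc_Z]$, where $Z$ runs over projective resolutions of the closed subvarieties of $X$.
\end{proof}

\begin{lemma}
\label{lemm:v1}
Let $Z$ be a smooth projective variety with $\chi(Z,\Oc_Z)$ prime to $p$. There is a smooth projective $k$-scheme $Z'$ with a morphism $Z'\to Z$, of pure dimension $j(p-1)\leq\dim Z$ for some $j\geq0$, whose class in $\Ll/p$ is $v_1^j$.
\end{lemma}
\begin{proof}
Let $I$ be the image of $\Omega(Z)\to\Ll/p$. This graded ideal is stable under the Landweber--Novikov operations, because these send the class of a smooth projective variety $Y$ to push-forwards of Chern classes of $-T_Y$. The Todd genus shows that the class of $Z$ is non-zero in $I$. A non-zero homogeneous element of $I$ of least dimension is primitive, that is, killed by all operations of positive degree. By Landweber's theorem \cite{Lan}, the primitive elements of $\Ll/p$ form the ring $\Fp[v_1]$. Thus $v_1^j\in I$ for some $j$ with $j(p-1)\leq\dim Z$. Modulo $p$, any combination of classes of varieties can be written with non-negative coefficients, hence is the class of a disjoint union.
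\end{proof}

\section{Equivariant classes}
\label{sect:classes}
Until the end of \S\ref{sect:isogeny} we assume that $k\subset\Cc$. We fix integers $s\geq1$ and $h\geq2$, and set
\[
n=p^s,\qquad q=p^h,\qquad Q=q^s=n^h,\qquad r=h-1,\qquad A=(\mu_n)^r.
\]
The character group of the $k$-group $A$ is $\widehat A=(\Zz/n)^r$. For a subgroup $\Lambda\subset A$, let $\Lambda^\perp\subset\widehat A$ consist of the characters trivial on $\Lambda$. There is a basis $\chi_1,\dots,\chi_r$ of $\widehat A$, and integers $0\leq\lambda_i\leq s$, such that $\Lambda^\perp$ is generated by the elements $p^{\lambda_i}\chi_i$. We say that this basis is \emph{adapted} to $\Lambda$. We then have $A/\Lambda\simeq\prod_i\mu_{p^{s-\lambda_i}}$.

\subsection{The coefficient rings}
Let $F$ be the Lubin--Tate formal group law \cite{LT} whose $p$-series is
\[
[p](x)=px+x^q.
\]
It has coefficients in $\Zz_p$, and satisfies $F(\zeta x,\zeta y)=\zeta F(x,y)$ when $\zeta^{q-1}=1$. So its classifying map $\Ll\to\Zz_p$ kills $\Ll_i$ unless $q-1$ divides $i$. Consider the rings
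\begin{align*}
E&=\Zz_p[[y_1,\dots,y_r]]/([n](y_1),\dots,[n](y_r)),\\
R&=E/p=\Fp[y_1,\dots,y_r]/(y_1^Q,\dots,y_r^Q).
\end{align*}
To $\chi=(m_1,\dots,m_r)\in\widehat A$ we attach $y_\chi\in E$, the formal sum of the elements $[m_i](y_i)$. In $R$ we have $y_{p\chi}=y_\chi^q$. The automorphisms of $\widehat A$ act on these rings, so the presentations above remain valid with $y_i=y_{\chi_i}$ for any basis $(\chi_i)$. The ring $R$ is graded by $\Zz/(q-1)$, each $y_\chi$ having degree one.

For $w\in R$, we let $\ord w$ be the least total degree of a monomial occurring in $w$, with $\ord0=\infty$. This is the order with respect to the maximal ideal of $R$, so it does not depend on the basis.

\subsection{The class of an action}
The group $A\subset\Gm^r$ acts freely on $U_N=(\mathbb{A}^{N+1}\smallsetminus0)^r$. For a quasi-projective scheme $Y$ with an $A$-action, we write $Y_N=(Y\times U_N)/A$. A character $\chi$ defines a line bundle $L_\chi$ on $Y_N$. The variety $U_N/A$ is a product of $r$ copies of the complement of the zero section of $\Oc(-n)$ over $\Pp^N$, whence
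\[
\Omega(U_N/A)=\Ll[y_1,\dots,y_r]/(y_i^{N+1},[n](y_i)).
\]
Here $[n]$ refers to the universal law, and the $y_i$ are the first Chern classes of the standard characters.

Let $W$ be a smooth projective scheme with an $A$-action. The classes of the morphisms $W_N\to U_N/A$ are compatible as $N$ varies. Passing to the limit and applying $\Ll\to\Zz_p$, we obtain an element
\[
[W]_A\in E.
\]
Complex realisation identifies the limit of the graded rings $\Omega(U_N/A)$ with $\MU^*(BA(\Cc))$, since the latter is $\MU^*[[y_1,\dots,y_r]]/([n](y_i))$ by \cite{Lan70}. Thus $[W]_A$ is the image of the usual equivariant cobordism class of the manifold $W(\Cc)$. We record three consequences of these descriptions.
\begin{enumerate}[label=(C\arabic*)]
\item\label{c:top} The element $[W]_A$ depends only on $W(\Cc)$ with its $A(\Cc)$-action, and is additive for disjoint unions.
\item\label{c:deg} If $W$ has pure dimension $m$, the image of $[W]_A$ in $R$ is homogeneous of degree $-m\in\Zz/(q-1)$.
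\item\label{c:inf} If $\Lambda$ acts trivially on $W$, the class is pulled back from the classifying space of $A/\Lambda$. So its image in $R$ lies in the subring generated by the $y_\chi$ with $\chi\in\Lambda^\perp$.
\end{enumerate}

\subsection{Supports}
Let $T$ be a smooth projective $k$-scheme with an $A$-action. An \emph{$A$-subvariety} of $T$ is the reduced preimage $S$ of a closed subvariety of $T/A$. It is equidimensional, and any $A$-subvariety $S'\subsetneq S$ has smaller dimension.

Let $\Lambda_S$ be the kernel of the action on $S$. The geometric components of $S$ are permuted transitively by $A(\bar k)$ and the Galois group together, and every subgroup of $A(\bar k)$ is normal and Galois stable. These components therefore have the same generic stabiliser, and $A/\Lambda_S$ acts freely on a dense invariant open subset of $S$.

For each $S$ we choose an equivariant projective resolution $\widetilde S\to S$ which is an isomorphism over the smooth locus. We let $w_S\in R$ be the image of $[\widetilde S]_A$.

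\begin{proposition}
\label{prop:cut}
Let $S$ be an $A$-subvariety of $T$, and $\chi\in\Lambda_S^\perp$. Then $y_\chi w_S$ belongs to the ideal of $R$ generated by the elements $w_{S'}$, for $A$-subvarieties $S'\subsetneq S$.
\end{proposition}
\begin{proof}
Take $N=Q-1$, and write $M(Y)=\Omega(Y_N)\otimes_\Ll\Fp$, the map $\Ll\to\Fp$ being given by $F$. This is a module over $M(\Spec k)=R$, on which $y_\chi$ acts as $c_1(L_\chi)$.

We first claim that, for a reduced invariant closed subscheme $Y\subset T$, the image of the push-forward $M(Y)\to R$ lies in the ideal generated by the $w_{S'}$ with $S'\subset Y$. We argue by noetherian induction. Since $\Omega$ is generated by classes of irreducible varieties, we may assume that $Y$ is an $A$-subvariety. Let $x\in M(Y)$. Let $Y^\circ\subset Y$ be a smooth dense invariant open subset on which $A/\Lambda_Y$ acts freely. The morphism
\[
Y^\circ_N\longrightarrow(Y^\circ/A)\times(\Pp^N)^r
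\]
is a torsor under the split torus $\Gm^r/\Lambda_Y$. The pull-back along it is surjective, by homotopy invariance and localisation. By the projective bundle theorem, the restriction of $x$ to $Y^\circ$ is thus an $R$-linear combination of classes pulled back from $Y^\circ/A$. After shrinking $Y^\circ$, generic constancy allows us to assume that these are multiples of the fundamental class. So for some $f\in R$, the element $x-f\cdot[\widetilde Y_N\to Y_N]$ vanishes in $M(Y^\circ)$, and comes from $M(Y\smallsetminus Y^\circ)$. The claim follows by induction.

Now let $S^\circ\subset S$ be an open subset as above. Since $\chi$ is a character of $A/\Lambda_S$, the line bundle $L_\chi$ on $S^\circ_N$ is pulled back from $S^\circ/A$. After shrinking $S^\circ$ it is trivial. Then $y_\chi\cdot[\widetilde S_N\to S_N]$ comes from $M(S\smallsetminus S^\circ)$, and we apply the claim to $Y=S\smallsetminus S^\circ$.
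\end{proof}

\section{Reducing the dimension}
\label{sect:reduce}
We keep the scheme $T$ of the previous section. The next lemma is the place where the arithmetic of $k$ enters.

\begin{lemma}
\label{lemm:point}
Assume that $T$ has an $A$-subvariety $S$ with $w_S\neq0$ and $\dim S<q-1$. Then $T$ has a point over $k(a_1^{1/n},\dots,a_r^{1/n})$, for some $a_1,\dots,a_r\in k^\times$.
\end{lemma}
\begin{proof}
Choose such an $S$ of least dimension, and a basis adapted to $\Lambda=\Lambda_S$. The elements $z_i=y_i^{q^{\lambda_i}}$ generate the subring
\[
\Fp[z_1,\dots,z_r]/\big(z_i^{q^{s-\lambda_i}}\big)\subset R.
\]
It contains $w_S$ by \ref{c:inf}, and $z_iw_S=0$ for all $i$ by Proposition~\ref{prop:cut}. So $w_S$ is a scalar multiple of $\prod_iy_i^{Q-q^{\lambda_i}}$, whose degree is divisible by $q-1$. By \ref{c:deg} the integer $\dim S$ is divisible by $q-1$, hence is zero.

Thus $S$ is an $A/\Lambda$-torsor over a finite extension $l/k$, and $S(\Cc)$ is the union of $[l:k]$ copies of $(A/\Lambda)(\Cc)$. By \ref{c:top}, the element $w_S$ is a multiple of $[l:k]$. As $w_S\neq0$ and $k$ is $p$-special, we have $l=k$. By Kummer theory $S=\Spec k[x_1,\dots,x_r]/(x_i^{p^{s-\lambda_i}}-a_i)$ for some $a_i\in k^\times$.
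\end{proof}

Given an integer $d\geq1$, we define integers $b_m,c_m$ for $m=s,\dots,0$ by
\[
b_s=1,\quad c_s=d,\qquad b_{m-1}=b_m+c_m,\quad c_{m-1}=d\cdot n^{2b_{m-1}}.
\]
We write $c(p,s,d)=c_0$. This integer does not depend on $h$.

\begin{proposition}
\label{prop:reduce}
Assume that the following conditions hold.
\begin{enumerate}[label=(\roman*)]
\item\label{it:fixed} For every subgroup $\Lambda\subset A$, the fixed locus satisfies $\dim T^\Lambda\leq d\cdot[A:\Lambda]$.
\item\label{it:order} The image of $[T]_A$ in $R$ has order $<Q$.
\end{enumerate}
Then $T$ has an $A$-subvariety $S$ with $w_S\neq0$ and $\dim S\leq c(p,s,d)$.
\end{proposition}
\begin{proof}
We prove by descending induction on $m\in\{0,\dots,s\}$ that there is an $A$-subvariety $S$ with
\begin{equation}
\label{eq:induction}
\dim S\leq c_m\,p^{mr}\qquad\text{and}\qquad\ord w_S\leq b_m\,Q.
\end{equation}
The case $m=0$ is the proposition. The scheme $T$ is a disjoint union of smooth $A$-subvarieties, of dimension at most $dp^{sr}$ by \ref{it:fixed}. By \ref{it:order}, one of them satisfies \eqref{eq:induction} for $m=s$.

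Assume that \eqref{eq:induction} can be achieved for some $m\geq1$, and let $u=q^{s-m}$. Among the $A$-subvarieties minimising
\[
\varphi(S)=\ord w_S+u\cdot\dim S,
\]
choose one of least dimension, and call it $S$. Since $p^r\leq q$, we have
\begin{equation}
\label{eq:order}
\ord w_S\leq\varphi(S)\leq b_mQ+c_m\,q^{s-m}p^{mr}\leq b_{m-1}Q.
\end{equation}
For any $A$-subvariety $S'\subsetneq S$ we have $\varphi(S')>\varphi(S)$, and therefore $\ord w_{S'}>\ord w_S+u$.

Choose a basis adapted to $\Lambda_S$, and a monomial $y_1^{e_1}\cdots y_r^{e_r}$ of least degree occurring in $w_S$. Let $i$ be an index such that $\lambda_i\leq s-m$. Then $y_i^u$ is a multiple of $y_{p^{\lambda_i}\chi_i}$, so that Proposition~\ref{prop:cut} yields
\[
\ord(y_i^u\,w_S)>\ord w_S+u.
\]
Multiplication by $y_i^u$ is injective on the set of monomials that it does not kill. So it kills the chosen monomial, which means that $e_i\geq Q-u\geq Q/2$. By \eqref{eq:order}, there are at most $2b_{m-1}$ such indices $i$. For the others we have $s-\lambda_i\leq m-1$. Hence
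\[
[A:\Lambda_S]=\prod_ip^{s-\lambda_i}\leq n^{2b_{m-1}}\,p^{(m-1)r}.
\]
Since $S\subset T^{\Lambda_S}$, condition \ref{it:fixed} gives $\dim S\leq c_{m-1}p^{(m-1)r}$. Together with \eqref{eq:order}, this is \eqref{eq:induction} for $m-1$.
\end{proof}

\section{Powers and isogenies}
\label{sect:isogeny}
Let $Z$ be a smooth projective scheme. We denote by $Z^A$ the scheme of morphisms $A\to Z$, that is, the Weil restriction of $Z\times A$ along the finite \'etale morphism $A\to\Spec k$. It is smooth and projective, and $A$ acts on it by translation. Over $\bar k$ it is a product of $n^r$ copies of $Z$, and the fixed locus of a subgroup $\Lambda$ is a product of $[A:\Lambda]$ copies of $Z$. We now verify condition \ref{it:order} of Proposition~\ref{prop:reduce} for this action.

Let $\val$ be the valuation of $\overline{\Qq}_p$ such that $\val p=1$. The law $F$ turns the elements of positive valuation into a $p$-divisible abelian group. By \cite{LT}, its $p^m$-torsion subgroup is isomorphic to $(\Zz/p^m)^h$, and
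\begin{equation}
\label{eq:torsion}
\val z=\frac{1}{q^{m-1}(q-1)}\qquad\text{when $z$ has order $p^m$, with $m\geq1$.}
\end{equation}
Choose a subgroup $H\simeq(\Zz/n)^r$ of the $n$-torsion subgroup, and let $O$ be the ring of integers of $\Qq_p(H)$. Sending $y_1,\dots,y_r$ to a basis of $H$, we obtain a ring homomorphism
\[
\theta\colon E\to O,
\]
such that $\chi\mapsto\theta(y_\chi)$ is a bijection $\widehat A\to H$. Following Lubin \cite{Lub}, consider the series
\[
f(x)=\prod_{a\in H}F(x,a)=\Delta x+\cdots\in O[[x]],\qquad\text{where }\Delta=\prod_{a\in H\smallsetminus0}a\neq0.
\]
Let $\exp_F$ be the exponential of $F$. Let $F'$ be the formal group law over $O[1/p]$ with exponential $f(\exp_F(t/\Delta))$, and $\psi\colon\Ll\to O[1/p]$ its classifying map. By construction $f$ is a homomorphism from $F$ to $F'$. The next lemma is a form of the results of \cite{Qui,And}.

\begin{lemma}
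\label{lemm:genus}
We have $\theta([Z^A]_A)=\psi([Z])$. In particular $\psi(\Ll)\subset O$.
\end{lemma}
\begin{proof}
We work over $\Cc$. The fixed locus of $A$ in $Z^A$ is the diagonal $Z$, with normal bundle $\bigoplus_{\chi\neq0}T_Z\otimes\chi$. The elements $\theta(y_\chi)$, for $\chi\neq0$, are invertible in $O[1/p]$. By the localisation formula in complex cobordism \cite{tD}, the element $\theta([Z^A]_A)$ is the push-forward from $Z$ of the inverse of the Euler class of this bundle. In terms of the Chern roots $t_i$ of $T_Z$ in rational cohomology, this reads
\[
\theta([Z^A]_A)=\int_Z\prod_i\Big(\frac{t_i}{\exp_Ft_i}\prod_{a\in H\smallsetminus0}\frac1{F(\exp_Ft_i,a)}\Big)=\int_Z\prod_i\frac{t_i}{f(\exp_Ft_i)}.
\]
On a component of dimension $m$, replacing each $t_i$ with $t_i/\Delta$ and multiplying by $\Delta^m$ does not change the integral. It is therefore equal to $\int_Z\prod_it_i/f(\exp_F(t_i/\Delta))$, which is $\psi([Z])$. The last statement holds because the classes of smooth projective varieties generate $\Ll$.
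\end{proof}

\begin{lemma}
\label{lemm:newton}
We have $\val\psi(v_1)=\dfrac{q-p}{n(q-1)}<\dfrac1n$.
\end{lemma}
\begin{proof}
The element $\psi(v_1)$ is the coefficient of $x^p$ in the $p$-series $P\in O[[x]]$ of $F'$. We have $P(f(x))=f([p](x))$. Modulo the maximal ideal of $O$ we have $f(x)\equiv x^{|H|}$, hence $P(x)\equiv x^q$. So $P$ has $q$ zeros of positive valuation. On points of positive valuation, $f$ is a group homomorphism with kernel $H$. Thus these zeros are the elements $f(z)$, where $z$ runs over representatives of the $q$ cosets of $H$ in $[p]^{-1}H$.

The proportion of elements of order $n$ in $H$ is $1-p^{-r}=1-p/q$. So exactly $q-p$ of the cosets consist of points of order $p^{s+1}$. For those, \eqref{eq:torsion} gives
\[
\val f(z)=\sum_{a\in H}\val F(z,a)=\frac{n^{h-1}}{Q(q-1)}=\frac1{n(q-1)}.
\]
The other $p$ cosets consist of points of smaller order, and give zeros of strictly larger valuation. The Newton polygon of $P$ therefore has a vertex with abscissa $p$ and ordinate $(q-p)/(n(q-1))$.
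\end{proof}

\begin{proposition}
\label{prop:power}
Assume that the class of $Z$ in $\Ll/p$ is $v_1^j$, with $j\leq n$. Then the image of $[Z^A]_A$ in $R$ has order $<Q$.
\end{proposition}
\begin{proof}
By Lemma~\ref{lemm:genus}, the element $\theta([Z^A]_A)$ is congruent to $\psi(v_1)^j$ modulo $pO$. By Lemma~\ref{lemm:newton}, it has valuation $<1$. On the other hand $\val\theta(y_i)\geq1/Q$ by \eqref{eq:torsion}, so that $\theta$ maps the ideal $pE+(y_1,\dots,y_r)^Q$ into $pO$.
\end{proof}

\section{Points over radical extensions}
\label{sect:main}
We no longer assume that $k\subset\Cc$.

\begin{theorem}
\label{th:main}
For each $s\geq1$ there is an integer $r$, depending only on $p$ and $s$, with the following property. Let $X$ be a complete $k$-variety such that $d_X=1$ and $\dim X<(p-1)(p^s+1)$. Then $X$ has a point over $k(a_1^{1/p^s},\dots,a_r^{1/p^s})$, for some $a_1,\dots,a_r\in k^\times$.
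\end{theorem}
\begin{proof}
Let $d=(p-1)p^s$. Choose $h\geq2$ such that $p^h-1>c(p,s,d)$, and let $r=h-1$.

By Lemma~\ref{lemm:smooth}, we may assume that $X$ is smooth and projective, with $\chi(X,\Oc_X)$ prime to $p$. Then $X$ is defined over a finitely generated subfield of $k$. The algebraic closure of this subfield in $k$ is countable and $p$-special. We may replace $k$ with it, and thus assume that $k\subset\Cc$.

Lemma~\ref{lemm:v1} provides a morphism $Z\to X$, where $Z$ is smooth and projective of dimension $j(p-1)\leq\dim X$, with class $v_1^j$ in $\Ll/p$. We have $j\leq p^s$, and so $\dim Z\leq d$. The scheme $T=Z^A$ satisfies condition \ref{it:fixed} of Proposition~\ref{prop:reduce}. It satisfies condition \ref{it:order} by Proposition~\ref{prop:power}. Therefore $T$ has an $A$-subvariety $S$ with $w_S\neq0$ and $\dim S<p^h-1$. By Lemma~\ref{lemm:point}, the scheme $T$ has a point over a field of the required form. Evaluation at the unit of $A$ gives a morphism $T\to Z\to X$.
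\end{proof}

\begin{theorem}
\label{th:index}
Let $K$ be an algebraic extension of $k^{\rad}$, and $X$ a complete $K$-variety. Then $n_X=d_X$.
\end{theorem}
\begin{proof}
The field $K$ is $p$-special. Assume first that $d_X=1$. By Lemma~\ref{lemm:smooth}, we may suppose that $X$ is smooth and projective, with $\chi(X,\Oc_X)$ prime to $p$. It descends to a variety $V$ over a finite subextension $l/k$ of $K/k$. By the K\"unneth formula, the structure sheaf of the Weil restriction $R_{l/k}V$ has Euler characteristic $\chi(X,\Oc_X)^{[l:k]}$. So Theorem~\ref{th:main} applies to some component of $R_{l/k}V$. Thus $V$ has a point over the $l$-algebra $l\otimes_kk^{\rad}$, which maps to $K$, and $X(K)\neq\emptyset$.

In general let $N=d_X$, a power of $p$. Choose $Z\to X$ as in Lemma~\ref{lemm:smooth}, so that $e=\chi(Z,\Oc_Z)$ has the same $p$-adic valuation as $N$. Taking invariants in the K\"unneth formula, we get
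\[
\chi(\Sym^NZ,\Oc)=\binom{e+N-1}{N}=\frac eN\prod_{i=1}^{N-1}\frac{e+i}{i},
\]
which is prime to $p$. By d\'evissage, $\Sym^NZ$ has a closed subvariety $Y$ with $d_Y=1$. By the first case, $\Sym^NZ$ has a rational point. This gives a zero-cycle of degree $N$ on $Z$, hence on $X$. So $n_X\mid d_X$, and the converse is clear.
\end{proof}

\section{Examples}
\label{sect:examples}

\begin{corollary}
\label{cor:rc}
Every smooth, complete, geometrically rationally connected variety over an algebraic extension of $k^{\rad}$ has a rational point.
\end{corollary}
\begin{proof}
Such a variety satisfies $d_X=1$ by \cite[Proposition~6.4]{Hau}.
\end{proof}

\begin{example}[Other varieties]
Theorem~\ref{th:index} is not limited to varieties covered by rational curves. Over $k^{\rad}$, a smooth projective geometrically connected surface $X$ with $H^1(X,\Oc_X)=H^2(X,\Oc_X)=0$ has a rational point. A K3 surface has a rational point if $p$ is odd, and a point of degree at most two if $p=2$.
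\end{example}

\begin{example}[Hypersurfaces]
The structure sheaf of a hypersurface of degree at most $m$ in $\Pp^m$, possibly non-reduced, has Euler characteristic $1$. So the hypersurface contains a subvariety $X$ with $d_X=1$, and the field $k^{\rad}$ is $C_1$. Its absolute Galois group is a pro-$p$-group of cohomological dimension at most one, hence is free. In particular, for a field of characteristic zero containing the $p$-power roots of unity, the closed commutator subgroup of a Sylow pro-$p$-subgroup of the absolute Galois group is free, as predicted in \cite{Bog}.
\end{example}

\begin{example}[The exponent]
\label{ex:fermat}
Let $m=p^s$, and let $k$ be a maximal prime-to-$p$ extension of $\Cc((t_1))\cdots((t_m))$. Its value group is $\Gamma=\Zz_{(p)}^m$. The Fano hypersurface
\[
x_0^m+t_1x_1^m+\dots+t_mx_m^m=0
\]
has dimension $p^s-1$. An extension generated by $p^{s-1}$-th roots of elements of $k$ lies in $k(t_1^{1/p^{s-1}},\dots,t_m^{1/p^{s-1}})$, whose value group is $p^{1-s}\Gamma$. Over this field, the non-zero terms of the equation have valuations which are distinct modulo $p\Gamma$, so there is no point.

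Taking products with projective spaces, we see that the exponent in Theorem~\ref{th:main} is optimal whenever $p^s-1\leq\dim X<(p-1)(p^s+1)$. In the remaining dimensions it is optimal up to a factor $p$. For $s=1$, the bound $\dim X<p^2-1$ is sharp.
\end{example}

\section{Varieties of small dimension}
\label{sect:small}
The integer $r$ given by the proof of Theorem~\ref{th:main} is enormous. In small dimension a more elementary argument gives a good bound, and applies to symbol length as well.

For a projective $k$-scheme $T$, let $e(T)$ be the least dimension of a closed subvariety $Z$ with $\chi(Z,\Oc_Z)$ prime to $p$, or $\infty$ if there is none. A coherent sheaf whose support has dimension $<e(T)$ has Euler characteristic divisible by $p$. We have $e(T)=0$ if and only if $T(k)\neq\emptyset$.

\begin{proposition}
\label{prop:descent}
Let $T,T'$ be projective $k$-schemes, and $m\geq0$. Assume that for each field extension $K/k$ with $T(K)\neq\emptyset$, there are $f_1,\dots,f_m\in K$ with the following property: if $K'\supset K$ is cyclic of degree $p$ over a subfield $K_1\supset k(f_1,\dots,f_m)$, then $T'(K_1)\neq\emptyset$. If $0<e(T)<\infty$ and $m\leq e(T)$, then
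\[
e(T')\leq e(T)-(p-1).
\]
\end{proposition}
\begin{proof}
Let $Z\subset T$ be a subvariety of dimension $e=e(T)$ with $\chi(Z,\Oc_Z)$ prime to $p$, and let $K=k(Z)$. There is a subfield $K_0\supset k(f_1,\dots,f_m)$ of $K$ with $[K:K_0]$ finite and divisible by $p$. Indeed, if $K$ is transcendental over $k(f_1,\dots,f_m)$, we adjoin the $p$-th powers of a transcendence basis. Otherwise $K_0=k(f_1,\dots,f_m)$ is purely transcendental. Then $p$ divides $[K:K_0]$, since otherwise specialisation would give a point of degree prime to $p$ on $Z$.

Sylow's theorem in a Galois closure of $K/K_0$ gives an extension $K'/K$ of degree prime to $p$, and a subfield $K_1\supset K_0$ over which $K'$ is Galois with group $C$ of order $p$. We may find a projective model $W$ of $K'$ with a $C$-action, a morphism $W\to Z$, and a $C$-invariant morphism $g\colon W\to T'$. For this, choose a projective model $W_0$ mapping to $Z$, and take the closure of $\Spec K'$ in $(\prod_{C}W_0)\times T'$. Pushing forward to $Z$, we see that coherent sheaves supported on a proper closed subset of $W$ have Euler characteristic divisible by $p$, and that
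\[
\chi(W,\Oc_W)\equiv[K':K]\cdot\chi(Z,\Oc_Z)\not\equiv0\pmod p.
\]

On the Grothendieck group of $C$-equivariant coherent sheaves on $W$, consider the linear form $\lambda(\Fc)=\sum_i(-1)^i\dim_kH^i(W,\Fc)^C$. Let $t$ be the twist by a non-trivial character of $C$ (note that $\mu_p\subset k$). Modulo $p$,
\[
\lambda\big((1-t)^{p-1}[\Oc_W]\big)\equiv\lambda\big((1+t+\dots+t^{p-1})[\Oc_W]\big)=\chi(W,\Oc_W)\not\equiv0.
\]
Let $U$ be the complement of the fixed locus in $W$. Equivariant sheaves on $U$ are sheaves on $U/C$, where $t$ is the twist by a line bundle. So $1-t$ lowers the filtration by dimension of supports on $U$. By localisation, $(1-t)^{p-1}[\Oc_W]$ is a combination of classes of equivariant sheaves on the fixed locus, and of equivariant sheaves with support of dimension $\leq e-(p-1)$. For a sheaf $\Fc$ of the first kind, $\lambda(\Fc)=\chi(\Fc^C)$ is divisible by $p$. Hence $\lambda(\Fc)$ is prime to $p$ for some $\Fc$ of the second kind. We conclude using the equality $\lambda(\Fc)=\sum_i(-1)^i\chi(T',(R^ig_*\Fc)^C)$.
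\end{proof}

Taking $m=0$ and $T'=\Spec k$, we see that $e(T)>0$ implies $e(T)\geq p-1$.

We apply the proposition to quotients $Y/G$, where $Y$ is projective and $G$ is a power of $\mu_p$. Such a quotient has a $K$-point if and only if the twist of $Y$ by some $G$-torsor over $K$ has one. Indeed the reduced fibre over a $K$-point is a torsor under a quotient of $G$, and lifts to a $G$-torsor.

\begin{corollary}
Let $X$ be a complete variety with $d_X=1$ and $\dim X<p^2-1$. Then $X$ has a point over $k(a_1^{1/p},\dots,a_r^{1/p})$, for some $a_i\in k^\times$ and $r\leq\dim X/(p-1)$.
\end{corollary}
\begin{proof}
By Lemma~\ref{lemm:smooth} we may assume that $X$ is projective. Let $T_i$ be the quotient by $G=(\mu_p)^i$ of the scheme of morphisms $G\to X$. It has a $K$-point if and only if $X$ has a point over some field $K(f_1^{1/p},\dots,f_i^{1/p})$. So the pair $(T_i,T_{i+1})$ satisfies the first assumption of Proposition~\ref{prop:descent}, with $m=i$.

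Suppose that $0<e(T_i)\leq\dim X-i(p-1)$. Since $e(T_i)\geq p-1$, we have $(i+1)(p-1)<p^2-1$, whence $i\leq p-1\leq e(T_i)$. Thus $e(T_{i+1})\leq\dim X-(i+1)(p-1)$. By induction, $e(T_r)=0$ for some $r\leq\dim X/(p-1)$.
\end{proof}

A \emph{symbol} is the Brauer class of a cyclic algebra $(a,b)$ of degree $p$.

\begin{corollary}
\label{cor:length}
Let $p$ be odd, and $D$ a central simple $k$-algebra. Assume that $D$ is split by the function field of a smooth complete variety $X$ with $d_X=1$ and $\dim X<(p-1)(p+3)/2$. Then the class of $D$ is a sum of at most $\dim X/(p-1)$ symbols.
\end{corollary}
\begin{proof}
The standard embedding $\mu_p\times\mu_p\subset\mathrm{PGL}_p$ makes $(\mu_p)^{2i}$ act on the Severi--Brauer variety $\SB(D\otimes M_p(k)^{\otimes i})$. Let $T_i$ be the quotient. It has a $K$-point if and only if $D_K$ is a sum of $i$ symbols. Take for $f_1,\dots,f_{2i}$ the entries of these symbols. Over a field $K_1$ as in Proposition~\ref{prop:descent}, the difference between $D$ and their sum is split by a cyclic extension of degree $p$, hence is a symbol. So $(T_i,T_{i+1})$ satisfies the first assumption of that proposition, with $m=2i$.

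Resolving the rational map $X\dasharrow\SB(D)$ does not change $d_X$ \cite[Corollary~4.4]{Hau}, and so $e(T_0)\leq\dim X$. If $0<e(T_i)\leq\dim X-i(p-1)$, then $i+1<(p+3)/2$, whence $2i\leq p-1\leq e(T_i)$. We conclude by induction as above.
\end{proof}

\begin{example}[Splitting varieties]
At the end of \cite{Hau}, Haution asks whether the Severi--Brauer variety of a $p$-primary division algebra $D$ has the least dimension among smooth, complete, geometrically rational splitting varieties. Let $p$ be odd, and let $D$ have exponent $p$ and symbol length $\ell\leq(p+3)/2$. By Corollary~\ref{cor:length} this least dimension is exactly $\ell(p-1)$, whatever the index of $D$. It is attained by a product of $\ell$ Severi--Brauer varieties.

In particular, a division algebra of degree $p^2$ over $k$ is decomposable if and only if it has a smooth, complete, geometrically rational splitting variety of dimension $<3(p-1)$. This may be compared with the obstruction to decomposability found by Karpenko in the Chow groups of $\SB(D)$ \cite{Kar}. We do not know whether Corollary~\ref{cor:length} holds, for algebras of exponent $p$, without the restriction on $\dim X$.
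\end{example}

\end{document}
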